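\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

\title{Explicit Uncertainty Relations of Linear Order\\ for Shift-Invariant Signals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Uncertainty relations based on coherence guarantee that convex optimization finds the sparsest decomposition of a signal in two orthonormal bases when about $\sqrt N$ of the $2N$ generators are active. A random pair of bases allows a number proportional to $N$. Here we construct such a pair deterministically, in time polynomial in $N$, in every shift-invariant space with $N$ orthonormal generators. A fraction $\delta$ of the generators carries at most a fraction $\delta^{1/2-o(1)}$ of the $\ell_1$ mass of the two expansions, and the exponent $1/2$ is the best possible. As a result, every decomposition with at most $c_0N$ active generators is recovered stably by a finite-dimensional convex program. Geometrically, the pair is an explicit Kashin splitting with constant distortion for every exponent $p<2$. We then construct frames of constant redundancy for which the uncertainty relation becomes an approximate equality. This gives an explicit form of the Johnson--Schechtman theorem: a deterministic embedding of $\ell_p^N$ into $\ell_1^{O(N)}$ with distortion $1+\epsilon$, for $1<p<2$.
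\end{abstract}

\section{Introduction}

An uncertainty relation limits how concentrated two expansions of one signal can be. Donoho and Stark \cite{DS89} studied such limits for the discrete time and frequency bases. Donoho and Huo \cite{DH01} and Elad and Bruckstein \cite{EB02} extended them to arbitrary pairs of orthonormal bases, and used them to show that $\ell_1$ minimization finds sparse decompositions. Eldar \cite{E09} carried this theory over to analog signals in shift-invariant (SI) spaces, where sparsity is the number of active generators. All these results are expressed through the coherence of the bases. With $N$ generators the coherence is at least $1/\sqrt N$, so the guarantees end at sparsity of order $\sqrt N$.

Much better pairs exist. By Kashin's theorem \cite{K77}, $\RR^{2N}$ splits into two orthogonal halves on which the normalized $\ell_1$ and $\ell_2$ norms are equivalent. A random rotation provides such a splitting, and with it a pair of bases in which $\ell_1$ minimization succeeds up to sparsity proportional to $N$. The proof does not identify a good rotation, and finding one explicitly is a long-standing problem \cite{S04,S06}.

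Two lines of work address explicit constructions. The first seeks restricted isometries. Bourgain et al.\ \cite{BDFKK11} passed the exponent $1/2$, and K\"ummerle and Mixon \cite{KM26} recently reached $2/3$. The second uses expander graphs. It gives matrices that recover linearly many nonzero entries \cite{BGIKS08}, large subspaces on which the $\ell_1$ and $\ell_p$ norms are equivalent for $p<2$ \cite{K11,GMM22}, and nearly Euclidean subspaces \cite{I07,GLR10}. These constructions control a single subspace. A pair of bases requires control of a subspace and of its orthogonal complement together. The sparse linear constraints used in the expander method lie in that complement, and thus destroy the required property.

In this paper we construct a pair of orthonormal bases that supports recovery at linear sparsity. We start from local incoherent measurements placed on expander graphs, in the spirit of \cite{I07,GLR10}, using the graphs of Capalbo, Reingold, Vadhan and Wigderson \cite{CRVW02}. Two further steps treat the complement. First, each group of measurements receives private coordinates, which dominate its $\ell_1$ norm without hiding the large entries that the group should detect. Second, the measurements of a vector are written back into reserved coordinates of the same vector.

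We also consider redundant frames. Johnson and Schechtman \cite{JS82} proved by a random construction that $\ell_p^N$ embeds almost isometrically into $\ell_1^{O(N)}$ for $1<p<2$. Derandomization by limited independence, as in \cite{KNW10}, leads to polynomial dimension, and the subspaces of \cite{K11} need not be copies of $\ell_p^N$. We give a deterministic embedding of linear dimension. We know of no published explicit construction of either such an embedding or such a pair of bases. Neither of our results reaches constant distortion at the Euclidean exponent $p=2$.

Section~\ref{sec:prob} formulates the problem and Section~\ref{sec:ur} states the uncertainty relation. The bases are built in Section~\ref{sec:con} and applied to sparse decomposition in Section~\ref{sec:rep}. Frames are treated in Section~\ref{sec:frame}.

We write $[N]=\{1,\ldots,N\}$, and logarithms are to base $2$. The restriction of a vector $x$ to a set $S$ is $x_S$. The moduli of its entries, in decreasing order, are $x_1^*\geq x_2^*\geq\cdots$, and $\|x\|_{[s]}=x_1^*+\cdots+x_s^*$. For a matrix, $\|A\|$ is the spectral norm. The letter $C$ denotes an absolute constant whose value may change. An object is \emph{explicit} if a deterministic algorithm computes it in time polynomial in the dimension. All explicit matrices below have rational entries.

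\section{Problem Formulation}
\label{sec:prob}

\subsection{Discrete Uncertainty Principles}

Let $a,b\in\RR^N$ be the expansions of a nonzero vector in two orthonormal bases, so that $b=Ua$ for an orthogonal matrix $U$. With the coherence $\mu=\max|U_{r\ell}|$, we have $\|a\|_0+\|b\|_0\geq 2/\mu$. Furthermore, $\ell_1$ minimization recovers every decomposition with fewer than $(\sqrt2-0.5)/\mu$ terms \cite{EB02}.

The exact condition for recovery concerns $\ell_1$ mass. All $k$-sparse decompositions are recovered if and only if
\begin{equation}
\|a_{S_1}\|_1+\|b_{S_2}\|_1<\tfrac12\left(\|a\|_1+\|b\|_1\right)
\end{equation}
for every such pair $a,b$ and all sets with $|S_1|+|S_2|\leq k$ \cite[Ch.~4]{FR13}. We therefore look for uncertainty relations of this form.

\subsection{Shift-Invariant Signal Expansions}

Let $\{\phi_\ell(t-nT):\ell\in[N],\,n\in\ZZ\}$ be an orthonormal basis of a subspace $\A\subset L_2$. A signal in $\A$ has the form
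\begin{equation}
x(t)=\sum_{\ell=1}^N\sum_{n\in\ZZ}a_\ell[n]\phi_\ell(t-nT).
\end{equation}
As in \cite{E09}, generator $\ell$ is active if the sequence $a_\ell$ is nonzero. We write $a[n]$ for the vector with entries $a_\ell[n]$, and set $\|a\|_{2,p}=(\sum_\ell\|a_\ell\|_2^p)^{1/p}$.

\subsection{Analog Problem Formulation}

A symmetric orthogonal matrix $U$ defines a second set of orthonormal generators of $\A$,
\begin{equation}
\label{eq:psi}
\psi_\ell(t)=\sum_{r=1}^N U_{r\ell}\phi_r(t).
\end{equation}
The coefficients of $x(t)$ in this basis are $b[n]=Ua[n]$. Our problem is to find an explicit $U$ such that no small fraction of the $2N$ generators can carry much of $\|a\|_{2,1}+\|b\|_{2,1}$. The fraction must not depend on $N$. Sequences supported on $n=0$ give back the discrete problem.

\section{Uncertainty Relations of Linear Order}
\label{sec:ur}

Our bounds use the function
\begin{equation}
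\rho(\delta)=\sqrt\delta\;2^{C_0(\log\log(4/\delta))^3},\qquad 0<\delta\leq1,
\end{equation}
where $C_0$ is a sufficiently large absolute constant. Note that $\rho(\delta)=\delta^{1/2-o(1)}$ as $\delta\to0$.

\begin{theorem}
\label{thm:ur}
For every $N$ there is an explicit symmetric orthogonal $N\times N$ matrix $U$ with the following property. Let $a,b$ be the coefficient sequences of any $x(t)\in\A$ in the bases generated by $\{\phi_\ell\}$ and by (\ref{eq:psi}). If $1\leq s\leq N$ and $|S_1|,|S_2|\leq s$, then
\begin{equation}
\label{eq:ur}
\|a_{S_1}\|_{2,1}+\|b_{S_2}\|_{2,1}\leq\rho(s/N)\left(\|a\|_{2,1}+\|b\|_{2,1}\right).
\end{equation}
Moreover, for each $1\leq p<2$ there is a constant $C_p$ such that
\begin{equation}
\label{eq:lp}
\|a\|_{2,p}+\|b\|_{2,p}\leq C_pN^{1/p-1}\left(\|a\|_{2,1}+\|b\|_{2,1}\right).
\end{equation}
\end{theorem}

In the discrete case, (\ref{eq:lp}) says that the normalized $\ell_1$ and $\ell_p$ norms are equivalent on both of the orthogonal halves $\{(a,Ua)\}$ and $\{(a,-Ua)\}$ of $\RR^{2N}$.

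The square root in $\rho$ cannot be improved for any pair of orthonormal bases. Indeed, let $a$ consist of $s$ sequences of unit norm, indexed by $S_1$. Then $\|b\|_{2,1}\leq\sqrt{sN}$, so the share of $S_1$ is at least $s/(s+\sqrt{sN})\geq\frac12\sqrt{s/N}$.

We derive Theorem~\ref{thm:ur} from the following statement, which is proved in Section~\ref{sec:con}.

\begin{theorem}
\label{thm:split}
For every $N$ there is an explicit subspace $\X\subset\RR^N$ such that
\begin{equation}
\label{eq:split}
\|z\|_{[s]}\leq\tfrac12\rho(s/N)\|z\|_1,\qquad z\in\X\cup\X^\perp,\quad 1\leq s\leq N.
\end{equation}
\end{theorem}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:ur}]
Let $U$ be the reflection that equals $I$ on $\X$ and $-I$ on $\X^\perp$. It is computed from a basis of $\X$ by rational linear algebra. For $a\in\RR^N$ and $b=Ua$ we have $a+b\in\X$ and $a-b\in\X^\perp$. Hence each of $\|a\|_{[s]}$ and $\|b\|_{[s]}$ is at most
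\[
\tfrac12\left(\|a+b\|_{[s]}+\|a-b\|_{[s]}\right)\leq\tfrac12\rho(s/N)\left(\|a\|_1+\|b\|_1\right).
\]
This is (\ref{eq:ur}) for real scalars.

We pass to sequences by a standard averaging argument; see \cite{LL11}. Regard the real span of $a_1,\ldots,a_N$ as a real Hilbert space, and let $g$ be a standard Gaussian vector in it. Apply the scalar inequality to the vector with entries $\inner{g}{a_\ell}$ and take expectations. Since $\EE|\inner{g}{v}|=\sqrt{2/\pi}\,\|v\|_2$, we obtain (\ref{eq:ur}).

By (\ref{eq:ur}), the $s$th largest of the norms $\|a_\ell\|_2$ is at most $s^{-1}\rho(s/N)(\|a\|_{2,1}+\|b\|_{2,1})$, and the same holds for $b$. Choose $\gamma>0$ with $p(1/2+\gamma)<1$ and use $\rho(\delta)\leq C_\gamma\delta^{1/2-\gamma}$. Summing $p$th powers over $s$ gives (\ref{eq:lp}).
\end{IEEEproof}

\section{Constructing the Bases}
\label{sec:con}

\subsection{Local Measurements}

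We need two ingredients. The first distributes coordinates among small sets, which we call buckets. It is a restatement of the lossless expanders of \cite{CRVW02}.

\begin{proposition}
\label{prop:buckets}
Let $q\leq n$ be a power of two and let $0<\eta\leq1/4$. There is a power of two $d$ with $\log d\leq C\log^3(\log(2q)/\eta)$, and a list $\J$ of nonempty subsets of $[n]$, computable in time polynomial in $n$, $d$ and $1/\eta$, such that:
\begin{enumerate}
\item every bucket has at most $q$ elements, every index lies in exactly $d$ buckets, and $|\J|\leq3dn/q$;
\item every set $S$ with $|S|\leq\eta n/(Cqd)$ meets at least $(1-\eta)d|S|$ buckets.
\end{enumerate}
\end{proposition}
\begin{IEEEproof}
See Appendix~\ref{app:buckets}.
\end{IEEEproof}

The second ingredient is a union of incoherent bases that is also incoherent with a prescribed list of vectors.

\begin{proposition}
\label{prop:signs}
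Let $r\leq q$ be powers of two, and let at most $2r$ rational vectors $g_l\in\RR^r$ be given. There is an explicit $r\times q$ matrix $F$ with entries $\pm1$ such that $FF^T=qI$ and its columns satisfy
\[
|\inner{F_i}{F_{i'}}|\leq C\sqrt{r\log(2q)}\quad(i\neq i'),\qquad
|\inner{F_i}{g_l}|\leq C\|g_l\|_2\sqrt{\log(2q)}.
\]
\end{proposition}
\begin{IEEEproof}
See Appendix~\ref{app:signs}.
\end{IEEEproof}

Throughout this section, $w_j$ stands for $2^{C\log^3(j+2)}$, with an absolute constant $C$ that may change between occurrences. In this notation $w_j^2\leq w_j$, $w_{j+h}\leq w_jw_h$ and $\sum_{h\geq0}2^{-h/2}w_h\leq C$.

Let $L=\lfloor\log N\rfloor$ and $s_j=\lfloor N2^{-j}\rfloor$. We will establish bounds of the form
\begin{equation}
\label{eq:flat}
s_jx^*_{s_j}\leq w_j2^{-j/2}\Delta,\qquad 0\leq j\leq L,
\end{equation}
for a vector $x\in\RR^N$ and a number $\Delta$. Suppose that (\ref{eq:flat}) holds, and let $u_h$ retain the entries of $x$ whose ranks lie in $(s_{h+1},s_h]$. Then
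\begin{equation}
\label{eq:layers}
x=\sum_{h=0}^Lu_h,\qquad\|u_h\|_0\leq N2^{-h},\qquad\|u_h\|_2\leq w_h\Delta/\sqrt N.
\end{equation}
Summing over $h$ and using the Cauchy--Schwarz inequality gives, for $0\leq g\leq L$,
\begin{equation}
\label{eq:cons}
\|x\|_{[s_g]}\leq w_g2^{-g/2}\Delta,\qquad\|x\|_2\leq w_L\Delta/\sqrt N.
\end{equation}
With $\Delta=\|x\|_1$ and $g=\lfloor\log(N/s)\rfloor$, the first of these bounds implies (\ref{eq:split}) for $x$.

We now define the measurements. For $1\leq j\leq L$, let $\J_j$ be given by Proposition~\ref{prop:buckets} with $n=N$, $q=2^j$ and $\eta=1/4$. Then $d\leq w_j$ and $N2^{-j}\leq|\J_j|\leq w_jN2^{-j}$. Every set of $s_j$ indices meets at least $s_j/w_j$ buckets. To see this, apply the proposition to a subset of size $\lfloor N/(4Cqd)\rfloor$. If that size is zero, then $s_j\leq w_j$ and one bucket suffices.

Let $r_j$ be the largest power of four not exceeding $N/(6j^2|\J_j|)$. If there is none, then $2^j\leq w_j$ and we omit level $j$. At omitted levels and at $j=0$, (\ref{eq:flat}) holds for every $x$ with $\Delta=\|x\|_1$. At the remaining levels,
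\begin{equation}
\label{eq:rows}
2^j/w_j\leq r_j\leq2^j,\qquad\sum_jr_j|\J_j|\leq N/3.
\end{equation}

Take a matrix $F$ from Proposition~\ref{prop:signs} with $r=r_j$ and $q=2^j$. The vectors $g_l$ will be chosen later, and the constants in this subsection do not depend on them. For $J\in\J_j$, let $A_J$ be the $r_j\times N$ matrix whose columns $f_{J,i}$, $i\in J$, are distinct columns of $F/\sqrt{r_j}$, and whose other columns vanish. Let $A^{(j)}$ be the stack of these matrices. Each of its rows has at most $2^j$ nonzero entries, and
\begin{equation}
\label{eq:norm}
\|A_J\|\leq\|A^{(j)}\|\leq\sqrt{d\,2^j/r_j}\leq w_j.
\end{equation}

For $i\in J$, incoherence gives $|x_i|\leq|\inner{f_{J,i}}{A_Jx}|+w_j2^{-j/2}\|x_J\|_1$. We maximize over $i\in J$ and sum over the buckets. Since the $s_j$ largest entries meet at least $s_j/w_j$ buckets,
\begin{equation}
\label{eq:test}
s_jx^*_{s_j}\leq w_j\sum_{J\in\J_j}\max_{i\in J}|\inner{f_{J,i}}{A_Jx}|+w_j2^{-j/2}\|x\|_1.
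\end{equation}
The entries of $f_{J,i}$ have modulus $r_j^{-1/2}$, so that also
\begin{equation}
\label{eq:detect}
s_jx^*_{s_j}\leq w_j2^{-j/2}\left(\|A^{(j)}x\|_1+\|x\|_1\right).
\end{equation}

\subsection{Private Coordinates}

Carry out the preceding construction in dimension $r_j$ in place of $N$, with no prescribed vectors. Stack the identity matrix on the resulting measurements, and add zero rows to obtain a $2r_j\times r_j$ matrix $G_j$. By (\ref{eq:norm}), its rows have Euclidean norm at most $w_j$. By (\ref{eq:detect}) and (\ref{eq:cons}),
\begin{equation}
\label{eq:G}
\sqrt{r_j}\,\|v\|_2\leq w_j\|G_jv\|_1,\qquad v\in\RR^{r_j}.
\end{equation}
We return to dimension $N$, and take the rows of $G_j$ as the prescribed vectors at level $j$. This ensures that
\begin{equation}
\label{eq:hidden}
\|G_jf_{J,i}\|_\infty\leq w_j2^{-j/2},\qquad i\in J\in\J_j.
\end{equation}

Choose pairwise disjoint subsets of $[N]$ as follows: a set $I_J$ of size $2r_j$ for each bucket $J\in\J_j$, and a set $Z_j$ of size $r_j|\J_j|$ for each level $j$. There is room for them by (\ref{eq:rows}). Put $Z=\bigcup_jZ_j$. Let $E_Jv\in\RR^N$ be the vector $G_jv$ placed in the coordinates $I_J$. By (\ref{eq:norm}) and (\ref{eq:G}), we can fix integers $\kappa_j\leq w_j$ such that
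\begin{equation}
\label{eq:kappa}
\|A_J^Tv\|_1\leq2^{j/2}\|A_J\|\,\|v\|_2\leq\kappa_j\|E_Jv\|_1.
\end{equation}
Define the subspace
\begin{equation}
\Y=\Big\{\sum_j\sum_{J\in\J_j}(A_J^T+\kappa_jE_J)v_J:\ v_J\in\RR^{r_j}\Big\}.
\end{equation}

\begin{proposition}
\label{prop:Y}
Every $x\in\Y^\perp$ satisfies (\ref{eq:flat}) with $\Delta=\|x\|_1$. Every $y\in\Y$ satisfies $\|y_Z\|_1\leq\|y_{Z^c}\|_1$.
\end{proposition}
\begin{IEEEproof}
If $x\in\Y^\perp$, then $A_Jx=-\kappa_jE_J^Tx$. Therefore, by (\ref{eq:hidden}),
\[
|\inner{f_{J,i}}{A_Jx}|=\kappa_j|\inner{E_Jf_{J,i}}{x}|\leq w_j2^{-j/2}\|x_{I_J}\|_1.
\]
The sets $I_J$ are disjoint, so the first claim follows from (\ref{eq:test}).

Write $y\in\Y$ as $y'+y''$, where $y'=\sum A_J^Tv_J$ and $y''=\sum\kappa_jE_Jv_J$. The terms of $y''$ have disjoint supports, so (\ref{eq:kappa}) gives $\|y'\|_1\leq\|y''\|_1$. Since $y''$ vanishes on $Z$,
\[
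\|y_{Z^c}\|_1\geq\|y''\|_1-\|y'_{Z^c}\|_1\geq\|y'_Z\|_1=\|y_Z\|_1.
\]
\end{IEEEproof}

\subsection{Feeding the Measurements Back}

The subspace $\Y$ still contains sparse vectors. To remove them, let $Rz$ be the vector that equals $\lambda_jA^{(j)}z$ on each $Z_j$ and vanishes outside $Z$. The positive weights $\lambda_j$ are chosen below. We set
\begin{equation}
\X=(I-R^T)\Y^\perp,\qquad\text{so that}\qquad\X^\perp=\{z:\ z-Rz\in\Y\}.
\end{equation}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:split}]
We first treat $\X$. Let $x\in\Y^\perp$, and decompose it as in (\ref{eq:layers}) with $\Delta=\|x\|_1$. The vector $v=(A^{(j)})^T(u_h)_{Z_j}$ has at most $N2^{j-h}$ nonzero entries, and $\|v\|_2\leq w_jw_h\|x\|_1/\sqrt N$. Hence
\[
\|v\|_{[s_g]}\leq w_jw_h\min\{2^{-g/2},2^{(j-h)/2}\}\|x\|_1.
\]
We sum over $h$, using the first term of the minimum for $h\leq g+j$ and the second for larger $h$. Since $R^Tx=\sum_j\lambda_j(A^{(j)})^Tx_{Z_j}$, the result is
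\begin{equation}
\label{eq:pert}
\|R^Tx\|_{[s_g]}\leq\Big(\sum_j\lambda_jw_j\Big)w_g2^{-g/2}\|x\|_1.
\end{equation}
The constants here do not depend on the weights. We may therefore choose integers $\lambda_j^{-1}\leq w_j$, with a larger constant, so that $(\sum_j\lambda_jw_j)w_0\leq1/2$ in (\ref{eq:pert}). Taking $g=0$ shows that $z=x-R^Tx$ satisfies $\|z\|_1\geq\|x\|_1/2$. Combining (\ref{eq:cons}) with (\ref{eq:pert}) then gives $\|z\|_{[s_g]}\leq w_g2^{-g/2}\|z\|_1$ for all $g$. This proves (\ref{eq:split}) on $\X$.

Next let $z\in\X^\perp$ and $y=z-Rz\in\Y$. The vectors $y$ and $z$ agree outside $Z$. By Proposition~\ref{prop:Y},
\[
\|Rz\|_1=\|z_Z-y_Z\|_1\leq\|z_Z\|_1+\|y_{Z^c}\|_1=\|z\|_1.
\]
Thus $\|A^{(j)}z\|_1\leq\lambda_j^{-1}\|z\|_1\leq w_j\|z\|_1$. By (\ref{eq:detect}), $z$ satisfies (\ref{eq:flat}) with $\Delta=\|z\|_1$, which proves (\ref{eq:split}) on $\X^\perp$.

All the matrices involved are rational and computable in polynomial time. Gaussian elimination therefore yields a basis of $\X$ in polynomial time.
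\end{IEEEproof}

\section{Recovery of Sparse Representations}
\label{sec:rep}

Let $d_1(t),\ldots,d_{2N}(t)$ list the generators $\phi_\ell$ followed by the generators $\psi_\ell$ of Theorem~\ref{thm:ur}. We observe
\begin{equation}
x(t)=\sum_{\ell=1}^{2N}\sum_{n\in\ZZ}\gamma_\ell[n]d_\ell(t-nT)+e(t),\qquad\|e\|_2\leq\nu,
\end{equation}
and form the samples $c_\ell[n]=\inner{\phi_\ell(t-nT)}{x(t)}$. With $D=[I\ \ U]$, we have $\|c-D\gamma\|_{2,2}\leq\nu$. The natural estimate of $\gamma$ solves
\begin{equation}
\label{eq:inf}
\min_{\gamma'}\|\gamma'\|_{2,1}\quad\text{s.t.}\quad\|c-D\gamma'\|_{2,2}\leq\nu.
\end{equation}

As in \cite{ME08,E09}, a correlation matrix reduces this problem to a finite one. Write $\sum_nc[n]c[n]^H=VV^H$, where $V$ has full column rank, and consider
\begin{equation}
\label{eq:fin}
\min_\Gamma\sum_{\ell=1}^{2N}\|\Gamma^\ell\|_2\quad\text{s.t.}\quad\|V-D\Gamma\|_F\leq\nu.
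\end{equation}
Here $\Gamma^\ell$ is the $\ell$th row of $\Gamma$ and $\|\cdot\|_F$ is the Frobenius norm. This convex program has at most $2N^2$ unknowns. (If $c=0$, the estimate is zero.)

\begin{theorem}
\label{thm:rec}
There is an absolute constant $c_0>0$ with the following property. Let $\Gamma$ solve (\ref{eq:fin}), and put $\hat\gamma[n]=\Gamma V^\dagger c[n]$, where $V^\dagger$ is the pseudo-inverse of $V$. For every set $S$ of at most $c_0N$ generators,
\begin{equation}
\|\hat\gamma-\gamma\|_{2,1}\leq4\|\gamma_{S^c}\|_{2,1}+10\sqrt N\,\nu.
\end{equation}
In particular, when $\nu=0$, every decomposition with at most $c_0N$ active generators is recovered exactly.
\end{theorem}
\begin{IEEEproof}
The components of $V^\dagger c[n]$ are orthonormal sequences with the same span as $c_1,\ldots,c_N$. Projecting each $\gamma'_\ell$ onto this span increases neither the objective nor the residual in (\ref{eq:inf}). In these orthonormal coordinates (\ref{eq:inf}) becomes (\ref{eq:fin}). Hence $\hat\gamma$ solves (\ref{eq:inf}).

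Choose $c_0$ such that $\rho(\delta)\leq1/4$ for $\delta\leq c_0$. If $(a,b)$ lies in the null space of $D$, then $a$ and $-b$ represent the same signal. By Theorem~\ref{thm:ur}, every null vector $z_0$ thus satisfies $\|(z_0)_S\|_{2,1}\leq\frac14\|z_0\|_{2,1}$.

The rest is the usual null space argument \cite[Ch.~4]{FR13}. Let $z=\hat\gamma-\gamma$. Since $DD^T=2I$, we can write $z=z_0+\frac12D^TDz$ with $Dz_0=0$. Moreover $\|\frac12D^TDz\|_{2,1}\leq\sqrt N\|Dz\|_{2,2}\leq2\sqrt N\nu$. Therefore
\[
\|z_S\|_{2,1}\leq\tfrac14\|z\|_{2,1}+\tfrac52\sqrt N\nu.
\]
On the other hand, $\|\hat\gamma\|_{2,1}\leq\|\gamma\|_{2,1}$ implies $\|z\|_{2,1}\leq2\|z_S\|_{2,1}+2\|\gamma_{S^c}\|_{2,1}$. These two inequalities give the result.
\end{IEEEproof}

\section{Extension to Frames}
\label{sec:frame}

We now replace the second basis by $M$ generators $\sum_rW_{\ell r}\phi_r(t)$, where $W$ is a real $M\times N$ matrix. The frame coefficients of a signal are then $Wa[n]$. Constant redundancy lets us prescribe how their mass is distributed.

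For a random variable $\xi$, let $\xi^*$ be the decreasing rearrangement of $|\xi|$ on $[0,1]$. For $1<p<2$, let $\xi_p$ be the symmetric stable variable with characteristic function $e^{-c_p|t|^p}$, where $c_p=\int_0^\infty(1-\cos s^{-1/p})\,ds$. Define
\begin{equation}
\Lambda_p(\delta)=\frac{1}{\EE|\xi_p|}\int_0^\delta\xi_p^*(u)\,du.
\end{equation}

\begin{theorem}
\label{thm:frame}
Fix a rational $p\in(1,2)$ and $\epsilon\in(0,1)$. For every $N$ there is an explicit $M\times N$ matrix $W$, with $M\leq C(p,\epsilon)N$, such that
\begin{equation}
\label{eq:profile}
\big|\,\|Wx\|_{[s]}-\Lambda_p(s/M)\|x\|_p\big|\leq\epsilon\|x\|_p,\qquad x\in\RR^N,\quad1\leq s\leq M.
\end{equation}
In particular, $(1-\epsilon)\|x\|_p\leq\|Wx\|_1\leq(1+\epsilon)\|x\|_p$.
\end{theorem}

For analog signals, the Gaussian averaging of Section~\ref{sec:ur} and Jensen's inequality give
\[
(1-\epsilon)\|a\|_{2,p}\leq\|Wa\|_{2,1}\leq(1+\epsilon)\sqrt{\pi/2}\,\|a\|_{2,p}.
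\]
If $\Lambda_p(\delta)<1/2$ and $\epsilon$ is small, (\ref{eq:profile}) also shows that any $\delta M$ entries of a nonzero $Wx$ carry less than half its mass. Thus $\ell_1$ decoding corrects $\delta M$ arbitrary errors. As $p\to2$, the admissible $\delta$ approaches the threshold $0.239\ldots$ found in \cite{DMT07} for Gaussian matrices.

Like the probabilistic proof \cite{JS82}, our construction imitates a stable law. We first take scaled copies of $x$ at about $\log N$ levels. We then merge all but a constant number of the levels, with summable errors.

\subsection{Merging One Level}

Fix exponents $1<\alpha<p<\beta<2$, and let $f(v)=\min\{|v|^\alpha,|v|^\beta\}$. The functions $f(s^{1/2})$ and $f(s^{1/\beta})$ are increasing and concave on $s\geq0$, and hence subadditive. Each entry of a vector $u$ at level $j$ is given the weight $2^j/N$. We track the two quantities
\begin{equation}
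P_j(u)=\frac{2^j}{N}\sum_if(u_i),\qquad H_j(u,t)=\frac{2^j}{N}\sum_i(1-\cos tu_i).
\end{equation}
Note that $H_j(u,t)\leq(2+t^2)P_j(u)$. Also, $\sqrt{H_j(\cdot,t)}$ obeys the triangle inequality, since $1-\cos y=\frac12|1-e^{iy}|^2$.

\begin{proposition}
\label{prop:merge}
Fix an integer $K\geq1$ and positive numbers $t_0,P^*$. There is a $j_0$, independent of $N$, such that the following holds for $j_0<j\leq\lceil\log N\rceil$. There is an integer $0\leq j'<j$ and an explicit matrix $B_j$, with $2KN$ columns and at most $N/j^2$ rows, such that
\begin{equation}
\label{eq:merge}
P_{j'}(B_ju)\leq(1+j^{-2})P_j(u),\qquad|H_{j'}(B_ju,t)-H_j(u,t)|\leq j^{-2}
\end{equation}
whenever $P_j(u)\leq P^*$ and $|t|\leq t_0$.
\end{proposition}
\begin{IEEEproof}
Implied constants in this proof may depend on the fixed parameters. Let $\tau=j^{-6/(2-\beta)}$ and $\eta=j^{-C_1}$, where $C_1$ is a fixed integer with $C_1\geq3+6\beta/(2-\beta)$. Apply Proposition~\ref{prop:buckets} with $n=2KN$ and $q=2^{\lfloor j/2\rfloor}$, so that $d=2^{o(j)}$. Let $r$ be the largest power of two not exceeding $q/(6Kdj^2)$. Take $F$ from Proposition~\ref{prop:signs}, with no prescribed vectors.

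The vector $B_ju$ lists $Fu_J$ for all buckets $J$, where $u_J$ is padded with zeros to length $q$. Its length is at most $3dnr/q\leq N/j^2$. We set $j'=j-\log(dr)$, which lies in $[0,j)$ for large $j$.

The matrix $F^TF/r-I$ has entries of modulus at most $2^{-j/4+o(j)}$, and spectral norm at most $q/r=2^{o(j)}$. We interpolate between these two bounds by the Riesz--Thorin theorem. Since $\beta<2$, we obtain
\begin{equation}
\label{eq:rt}
\tfrac1r\|Fv\|_2^2\leq\|v\|_2^2+\zeta\|v\|_\beta^2\leq(1+\zeta)\|v\|_\beta^2,\qquad\zeta=2^{-\Omega(j)}.
\end{equation}
Concavity and subadditivity then give
\[
\frac1r\sum_if((Fv)_i)\leq f\big(\sqrt{1+\zeta}\,\|v\|_\beta\big)\leq(1+\zeta)\sum_if(v_i).
\]
Summing over the buckets proves the first inequality in (\ref{eq:merge}).

For the second, write $u=u'+u''$, where $u'$ retains the entries of modulus greater than $\tau$. We begin with $u''$. If $\|v\|_\infty\leq\tau$, then (\ref{eq:rt}) and the bound $\min\{2,y\}\leq2y^{\beta/2}$ give
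\begin{align*}
\frac1r\sum_i\big(1-\cos t(Fv)_i\big)&\leq\min\big\{2,\ t^2\|v\|_2^2+t^2\zeta\|v\|_\beta^2\big\}\\
&\leq\big(t^2\tau^{2-\beta}+2(t^2\zeta)^{\beta/2}\big)\sum_if(v_i).
\end{align*}
Hence $H_{j'}(B_ju'',t)=O(j^{-6})$. Likewise, $H_j(u'',t)\leq t^2\tau^{2-\beta}P^*=O(j^{-6})$.

The support $S$ of $u'$ satisfies $2^j|S|/N\leq P^*\tau^{-\beta}$. For large $j$ this implies $|S|\leq\eta n/(Cqd)$, so $S$ meets at least $(1-\eta)d|S|$ buckets. Consequently, at most $2\eta d|S|$ of the $d|S|$ incidences between $S$ and the buckets occur in buckets that contain more than one element of $S$. A bucket whose only element of $S$ is $i$ produces $r$ entries $\pm u_i$. Its contribution to $H_{j'}(B_ju',t)$ is exactly $1/d$ times that of $u_i$ to $H_j(u',t)$. Since $0\leq1-\cos y\leq2$,
\[
|H_{j'}(B_ju',t)-H_j(u',t)|\leq4\eta\,2^j|S|/N=O(j^{-3}).
\]
Finally, $H_j(u,t)=H_j(u',t)+H_j(u'',t)=O(1)$. The triangle inequality for $\sqrt{H_{j'}}$ now shows that $H_{j'}(B_ju,t)=H_j(u,t)+O(j^{-3})$, which suffices for large $j$.
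\end{IEEEproof}

\subsection{Construction of the Frame}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:frame}]
Every step below is linear in $x$, so we may assume that $\|x\|_p^p=N$. A change of variables then gives
\begin{equation}
\label{eq:scale}
\frac1N\sum_i\int_0^\infty h(x_is^{-1/p})\,ds=\int_0^\infty h(s^{-1/p})\,ds
\end{equation}
for every even function $h\geq0$. Put $P^*=8\int_0^\infty f(s^{-1/p})\,ds$, which is finite and depends only on the fixed exponents. We will choose parameters $t_0,K,j_0,m_0,\lambda$ in this order, depending only on $p$ and $\epsilon$.

\emph{Scaled copies:} Let $K\geq2$ be a power of two. For $-2\log K\leq j\leq\lceil\log N\rceil$ and $K<l\leq2K$, choose a rational number $c_{jl}$ that is within a factor $1+2/K$ of $s^{-1/p}$ throughout the interval $(l-1)2^j<s\leq l2^j$. These intervals tile a range that starts at $1/K$ and extends beyond $KN$. The vector $u^{(j)}$ at level $j$ lists the $K$ vectors $c_{jl}x$. Comparing with (\ref{eq:scale}), we obtain
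\begin{equation}
\label{eq:init}
\sum_jP_j(u^{(j)})\leq P^*/2,\qquad\sum_jH_j(u^{(j)},t)=c_p|t|^p+O(K^{1-2/p})
\end{equation}
for $|t|\leq t_0$, with an implied constant depending on $p$ and $t_0$.

The error in (\ref{eq:init}) has three parts. The range $s\leq1/K$ contributes at most $2/K$. The range $s>KN$ contributes $O(t^2K^{1-2/p})$, because $\|x\|_2^2\leq N^{2/p}$. Rounding contributes $O(1/K)$, because changing $v$ by a factor $1+O(1/K)$ changes $\cos tv$ by $O(f(v)/K)$.

\emph{Merging:} Take $j_0\geq2$ as in Proposition~\ref{prop:merge}, and process the levels $j>j_0$ in decreasing order. At level $j$, pad the current vector with zeros to length $2KN$, apply $B_j$, append the result to level $j'$, and delete level $j$. A level receives at most $N\sum_{j>j_0}j^{-2}\leq N$ entries, so the padding is possible. The total of the quantities $P_j$ grows by a factor of at most $\prod_{j>j_0}(1+j^{-2})<2$. Thus the proposition applies at every step, and the total of the quantities $H_j$ changes by at most $1/j_0$.

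A constant number of levels remain. Repeat each entry of level $j$ exactly $2^jK^2$ times, and list all the entries in one vector $y$. With $\theta=1/(K^2N)$,
\begin{equation}
\label{eq:y}
\theta\sum_if(y_i)\leq P^*,\qquad H(t):=\theta\sum_i(1-\cos ty_i)=c_p|t|^p+O(K^{1-2/p}+j_0^{-1}).
\end{equation}
Pad $y$ with zeros so that its length $n_1=O(N)$ is a perfect square and $m=\lfloor\theta n_1\rfloor\geq m_0$. Then $m=O(1)$.

\emph{Signed sums:} There is an explicit regular graph on $n_1$ vertices, of degree depending only on $\lambda$, whose nontrivial normalized eigenvalues have modulus at most $\lambda$. A power of the Margulis--Gabber--Galil graph will do \cite{HLW06}. For each walk $i_1,\ldots,i_m$ in this graph and each sign pattern $\sigma\in\{\pm1\}^m$, we output
\[
\xi=\sigma_1y_{i_1}+\cdots+\sigma_my_{i_m}.
\]
This defines a matrix $W_0$ with $M=O(N)$ rows. We regard $\xi$ as a uniformly chosen entry of $W_0x$.

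Each vertex of the walk is uniformly distributed. Averaging first over the signs, and using concavity and subadditivity, gives $\EE f(\xi)\leq(m/n_1)\sum_if(y_i)\leq P^*$. Hence
\begin{equation}
\label{eq:moment}
\EE|\xi|^\alpha\leq1+P^*.
\end{equation}
Next, $\EE e^{it\xi}=\EE\prod_{l=1}^m\cos ty_{i_l}$. Replacing one transition of the walk by an independent uniform choice changes this expectation by at most $\lambda$. Therefore
\[
\left|\EE e^{it\xi}-\left(1-\frac{H(t)}{\theta n_1}\right)^m\right|\leq m\lambda.
\]
By (\ref{eq:y}), taking $K,j_0,m_0$ large and then $\lambda$ small ensures that
\begin{equation}
\label{eq:cf}
\big|\EE e^{it\xi}-e^{-c_p|t|^p}\big|\leq1/t_0,\qquad|t|\leq t_0.
\end{equation}

As $t_0\to\infty$, the distance $\int_0^1|\xi^*-\xi_p^*|$ tends to zero uniformly over all variables that satisfy (\ref{eq:moment}) and (\ref{eq:cf}). Indeed, any sequence of such variables converges in law to $\xi_p$ by L\'evy's continuity theorem, and it is uniformly integrable by (\ref{eq:moment}). Since $\|W_0x\|_{[s]}=M\int_0^{s/M}\xi^*$, we obtain (\ref{eq:profile}) by choosing $t_0$ large and multiplying $W_0$ by a rational number close to $N^{1/p}/(M\,\EE|\xi_p|)$.
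\end{IEEEproof}

\section{Conclusion}

We constructed a pair of orthonormal bases in which convex optimization recovers every decomposition with a small constant fraction of active generators. This is the order attained by random bases, whereas coherence certifies only order $\sqrt N$. The same local measurements yield frames of constant redundancy whose coefficients have a prescribed distribution, and with them explicit almost isometric embeddings of $\ell_p^N$ into $\ell_1^{O(N)}$.

Two limitations remain. We have not optimized the constants, and the value of $c_0$ given by the proof is very small. In addition, at $p=2$ our pair has distortion bounded only by $2^{O((\log\log N)^3)}$. An explicit splitting with constant Euclidean distortion is still open.

\appendices

\section{Proof of Proposition~\ref{prop:buckets}}
\label{app:buckets}

We use the fully explicit construction of \cite[Sec.~7]{CRVW02}, which states the following. Let $q\leq n'$ be powers of two and let $0<\eta\leq1/4$. There is a power of two $d$ with $\log d\leq C\log^3(\log(2q)/\eta)$, and there are polynomial-time computable maps $h_1,\ldots,h_d:[n']\to[n'/q]$, such that
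\[
\Big|\bigcup_{l=1}^dh_l(S)\Big|\geq(1-\eta)d|S|\qquad\text{whenever}\qquad|S|\leq\frac{\eta n'}{Cqd}.
\]

Take $n\leq n'<2n$. Cut each nonempty set $[n]\cap h_l^{-1}(v)$ into pieces of size $q$ and at most one smaller piece. Let $\J$ list all the pieces, with multiplicity. Each index lies in one piece for each $l$, and $|\J|\leq dn/q+dn'/q\leq3dn/q$. The number of pieces that meet $S$ is at least $|\bigcup_lh_l(S)|$, which completes the proof.

\section{Proof of Proposition~\ref{prop:signs}}
\label{app:signs}

Let $H$ be the $r\times r$ Walsh--Hadamard matrix, and set $F=[\Sigma_1H\ \cdots\ \Sigma_{q/r}H]$, where the $\Sigma_k$ are diagonal sign matrices. Then $FF^T=qI$, and columns in the same block are orthogonal.

We choose the matrices $\Sigma_k$ one at a time by the method of conditional expectations \cite{AS16}. Consider the inner products of the columns of $\Sigma_kH$ with the earlier columns and with the nonzero vectors $g_l$. There are at most $3q^2$ of them. Each is a linear form $\inner{c}{\sigma}$ in the diagonal $\sigma$ of $\Sigma_k$, where $\|c\|_2$ equals $\sqrt r$ or $\|g_l\|_2$. Put $h=\lceil\log(3q^2)\rceil$. For independent uniform signs, Khintchine's inequality gives
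\[
\EE\sum_c\frac{\inner{c}{\sigma}^{2h}}{\|c\|_2^{2h}}\leq3q^2(2h)^h\leq(4h)^h.
\]
Fix the signs successively so that the conditional expectation never increases. These expectations are computed exactly in polynomial time, by updating the first $2h$ moments of each form one coordinate at a time. At the end, $|\inner{c}{\sigma}|\leq2\sqrt h\,\|c\|_2$ for every form, as required.

\end{document}
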